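\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\dnf}{\mathrm{dnf}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}

\title{\bf New Results on Derandomizing\\ Decision Tree Size and Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of turning a randomized decision tree with $S$
leaves for a total Boolean function of $n$ variables into a small
deterministic one. The best bound so far on the logarithm of the resulting
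size was $O(\log^4 S\cdot\log^3 n)$. We prove the bound $O(\log^3 S)$.
Thus Nisan's cubic bound for depth also holds for size, and any smaller
exponent would improve Nisan's theorem itself. For one-sided error, and for
passing from bounded error to zero error, we show that the exponent is
exactly~$2$. Furthermore, we refute the conjecture of Cornelissen, Mande and
Patro that rank and randomized rank are polynomially related: there are total
functions of randomized rank at most $2$ and rank $\Omega(\log n)$. The upper
bounds come from short descriptions of the branches of a recursion tree, a
method that Eiter, Gottlob and Makino used for monotone dualization.
\end{abstract}

{\small\noindent{\bf Keywords:} decision tree size, decision tree rank,
derandomization, query complexity, limited nondeterminism.}

\section{Introduction}

The {\em size} of a decision tree is its number of leaves. A {\em randomized}
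decision tree is a probability distribution over decision trees, and its size
is the largest size of a tree that it may use. This paper is about the
following problem.

\begin{center}
\fbox{\parbox{5.6in}{\smallskip
\centerline{Problem {\sc Size Derandomization}}
\medskip
\begin{tabular}{rp{4.6in}}
Given: & A randomized decision tree of size $S$ that computes a total function
$f:\{0,1\}^n\to\{0,1\}$ with error at most $1/3$.\\
Sought: & A deterministic decision tree for $f$ that is as small as possible
in terms of $S$.
\end{tabular}\smallskip}}
\end{center}

We write $L(f)$ for the least size of a deterministic tree for $f$, and
$L_2(f)$, $L_1(f)$ and $L_0(f)$ for the least size of a randomized tree with
two-sided, one-sided and zero error, respectively.

The corresponding problem for {\em depth} is classical. Nisan~\cite{nisan}
proved that the deterministic depth $D(f)$ is at most cubic in the
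bounded-error depth $R(f)$, and at most quadratic in the depth with one-sided
error. Kulkarni and Tal~\cite{kt}, improving on Midrijanis~\cite{mid}, showed
that the zero-error depth $R_0(f)$ is $O(R(f)^2\log R(f))$. The two quadratic
bounds are tight up to logarithmic factors~\cite{abblss}.

These arguments rest on short certificates, and they do not carry over to
size, because a small tree can have very long branches. Size matters in its
own right, e.g., in learning theory~\cite{eh}, and its logarithm
characterizes query complexity with AND and OR queries up to a factor
$O(\log n)$. The first polynomial relation for size was obtained by
Chattopadhyay, Dahiya, Mande, Radhakrishnan and Sanyal~\cite{cdmrs}:
\begin{equation}\label{eq:old}
\log L(f)=O(\log^4 L_2(f)\cdot\log^3 n).
\end{equation}
In terms of $\log L_2(f)$ alone this is a bound of degree seven. To our
knowledge it has not been improved, and it was open whether Nisan's exponents
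hold for size.

\medskip
\noindent{\bf Main Goal.} Our main goal is to show that they do, with no
dependence on $n$. To this end we give an algorithm {\sc Split}, which builds
a deterministic tree from a DNF for $f$ and a randomized tree for $f$. We then
show how to obtain the DNF from the randomized tree. This gives the following
results for every nonconstant total function~$f$.

\begin{itemize}
\item {\bf Two-sided error.} We prove $\log L(f)=O(\log^3 L_2(f))$. We do not
determine the optimal exponent in this case. It lies between $2$ and $3$, and
we show that an exponent $\gamma<3$ would imply $D(f)=O(R(f)^\gamma)$ for all
total $f$.

\item {\bf One-sided error.} We prove $\log L(f)=O(\log^2 L_1(f))$, and that
this is tight up to a constant factor.

\item {\bf Zero error.} We prove $\log L_0(f)=O(\log^2 L_2(f))$, again tight up
to a constant factor. The same proof gives $R_0(f)=O(R(f)^2)$ for depth, which
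removes the logarithmic factor from the bound of~\cite{kt}.

\item {\bf Other queries.} If $f$ can be computed with $k$ randomized AND and
OR queries, then $O(k^3\log^3 n)$ deterministic ones suffice; the bound
(\ref{eq:old}) gives $O(k^4\log^7 n)$. If a quantum algorithm computes $f$
with $Q$ queries from a fixed list of $M$ conjunctions of literals, then
$\log L(f)=O(Q^6\log^3(M+n))$.
\end{itemize}

\noindent{\bf Rank.} The {\em rank} of a decision tree, introduced by
Ehrenfeucht and Haussler~\cite{eh}, agrees with the logarithm of its size up
to a factor $O(\log n)$; see also~\cite{dm}. Cornelissen, Mande and
Patro~\cite{cmp} conjectured that rank and randomized rank are polynomially
related for total functions. This was confirmed in~\cite{cdmrs} up to a factor
polylogarithmic in $n$. We show that the conjecture itself is false: a
function can have randomized rank at most $2$, even with one-sided error, and
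rank $\Omega(\log n)$. We also prove that randomized rank $k$ implies rank
$O(k^3\log^2 n)$, and rank $O(k^2\log n)$ if the error is one-sided. For
one-sided error and constant $k\ge2$, the largest possible rank is therefore
$\Theta(\log n)$.

\medskip
\noindent{\bf Short descriptions of branches.} Our method comes from monotone
dualization. Algorithm~A of Fredman and Khachiyan~\cite{fk} repeatedly splits
on a frequent variable, so that one of the two moves destroys a noticeable
part of the {\em volume} of the instance. Eiter, Gottlob and
Makino~\cite[Section~5]{egm} observed that a branch of the recursion tree has
few such {\em left} moves, although it may have very many {\em right} moves.
Hence a branch has a description of $O(\log^3 v)$ bits, where $v$ is the
initial volume. For algorithm~B of~\cite{fk} they obtained shorter
descriptions, by charging the bits spent on a move to the volume that the move
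destroys. They used this to disprove duality with limited nondeterminism.

A tree whose branches have short descriptions has few leaves, so the same
accounting bounds size. We apply it with two changes. First, the leaves of a
randomized tree are not certificates, so counting them does not give a usable
volume. We use a maximum entropy instead. Second, we fix the price of every
move in advance, in proportion to the loss in logarithmic volume, and show
that some variable has prices that satisfy Kraft's inequality.

Several other ingredients are known. Finding the splitting variable by means
of a random input goes back to~\cite{fk}; we use a biased input, and pricing
answers by their probabilities is familiar from the asymmetric
Prover--Delayer game~\cite{bgl}. The entropy inequality (\ref{eq:opt}) is
standard~\cite{topsoe}. Building certificates by hitting minimal sensitive
blocks with runs of a randomized tree is the approach
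of~\cite{mid,kt,cdmrs}. Those papers count the blocks. We avoid the count by
describing a part of each block by a single leaf.

\medskip
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:split} presents and
analyzes algorithm {\sc Split}. Section~\ref{sec:size} derives the bounds on
size, and Section~\ref{sec:rank} those on rank.

\section{Preliminaries and Notation}\label{sec:prelim}

Throughout, $f:\{0,1\}^n\to\{0,1\}$ is nonconstant, $n\ge2$, and $\log$ has
base $2$. An input $x$ is a {\em $b$-input} if $f(x)=b$. A {\em literal} is a
pair $(i,b)$, read as $x_i=b$. A {\em subcube} $C$ is a set of literals on
distinct variables, which $C$ is said to {\em fix}. We write $x\in C$ if the
input $x$ satisfies all literals of $C$. Two subcubes {\em conflict} if one
contains $(i,b)$ and the other $(i,1-b)$ for some $i$ and $b$. A {\em
$b$-certificate} is a subcube that contains only $b$-inputs. We regard a DNF
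for $f$ as a set of $1$-certificates, called {\em terms}, that covers all
$1$-inputs, and $\dnf(f)$ is the least number of terms in it.

A decision tree $T$ never queries a variable twice on a branch. We identify
each node with the subcube of answers that lead to it, and $T[x]$ is the leaf
reached by $x$. Mark one of the two edges out of each inner node as {\em left}.
The {\em rank} of $T$ is the least $k$ such that, for some marking, every
branch has at most $k$ left moves. This agrees with the recursive definition
of~\cite{eh}; see~\cite{cmp}. A branch is determined by the positions of its
left moves, so, as is known from~\cite{eh},
\begin{equation}\label{eq:rank}
\text{a tree of rank $k$ has at most $\textstyle\sum_{j\le k}\binom nj\le(n+1)^k$ leaves.}
\end{equation}
Trees can be run one after another, skipping queries whose answers are known.
Bounds on size then multiply, while bounds on depth and rank add.

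The size, depth and rank of a randomized tree are the maxima over its support.
It has {\em bounded error} if it is correct with probability at least $2/3$ on
every input. It has {\em one-sided error} if, in addition, it is always correct
on $0$-inputs. It has {\em zero error} if it is never wrong, but may answer
``?'' with probability at most $1/3$. Thus $2\le L_2\le L_1\le L_0\le L$. We
define $\rk_2(f)$, $\rk_1(f)$ and $\rk(f)$ in the same way as $L_2(f)$,
$L_1(f)$ and $L(f)$.

Let $T$ be drawn from a bounded-error tree, and let $f(x)\ne f(y)$. With
probability at least $1/3$, $T$ is correct on both inputs. Hence
\begin{equation}\label{eq:third}
\Pr\nolimits_T[\,y\notin T[x]\,]\ge 1/3 .
\end{equation}
The following notion isolates this property.

\begin{definition}
Let $0<\delta\le1$. A set $\cS$ of subcubes is {\em $\delta$-separating} for
$f$ if for every input $x$ there is a distribution $\mu_x$ on
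$\{C\in\cS\mid x\in C\}$ such that $\Pr_{C\sim\mu_x}[y\notin C]\ge\delta$ for
all $y$ with $f(y)\ne f(x)$.
\end{definition}

For example, the six single literals are $1/2$-separating for the majority of
three bits: let $\mu_x$ be uniform on two positions where $x$ has the majority
value. The first two parts of the next proposition use the sampling argument
of Newman~\cite{newman}.

\begin{proposition}\label{prop:basic}
Suppose that $f$ has a bounded-error tree of size $S$. Then
\begin{itemize}
\item[(a)] $f$ has a $1/6$-separating set with at most $25nS$ members;
\item[(b)] $\dnf(f)\le nS$, if the error is one-sided;
\item[(c)] $f$ depends on at most $3S$ variables.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Draw $25n$ trees $T_j$ independently, and let $f(x)\ne f(y)$. By
(\ref{eq:third}) and Hoeffding's inequality, the probability that
$y\notin T_j[x]$ holds for fewer than a sixth of the indices $j$ is at most
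$e^{-25n/18}<4^{-n}$. So some choice of trees works for all pairs $(x,y)$. Take
their leaves, and let $\mu_x$ be the distribution of $T_j[x]$ for uniform $j$.

(b) Every leaf with label $1$ is a $1$-certificate. Among $n$ independent
trees, a given $1$-input reaches no such leaf with probability at most
$3^{-n}<2^{-n}$. So some $n$ trees cover all $1$-inputs.

(c) If $f$ depends on $x_i$, apply (\ref{eq:third}) to two inputs with
different values that differ only in $x_i$. It follows that $x_i$ occurs in the
random tree with probability at least $1/3$. Each tree has fewer than $S$ inner
nodes.
\end{proof}

\section{Splitting with Priced Moves}\label{sec:split}

In this section we fix a DNF for $f$ with $N$ terms, and a $\delta$-separating
set $\cS$ with $s$ members and distributions $\mu_x$. Call a subcube $\rho$
{\em open} if $f$ is not constant on it, and call the variables that $\rho$
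does not fix {\em free}.

For open $\rho$, let $A(\rho)$ be the set of terms that do not conflict with
$\rho$, and let $Y(\rho)$ be the set of $0$-inputs in $\rho$. Both sets are
nonempty. Let $K(\rho)$ be the convex hull of the distributions $\mu_y$ with
$y\in Y(\rho)$. Let $\pi_\rho$ be a member of $K(\rho)$ that maximizes the
entropy $H(\pi)=\sum_C\pi(C)\ln(1/\pi(C))$, and put $h(\rho)=H(\pi_\rho)$. Then
$0\le h(\rho)\le\ln s$. The quantities $\ln|A(\rho)|$ and $h(\rho)$ are the two
parts of our logarithmic volume.

For a free variable $x_i$ and $b\in\{0,1\}$, define the {\em frequencies}
\[
a_\rho(i,b)=\frac{|\{c\in A(\rho)\mid (i,1-b)\in c\}|}{|A(\rho)|},
\qquad
q_\rho(i,b)=\Pr_{C\sim\pi_\rho}[\,(i,1-b)\in C\,].
\]
They measure how much of $A(\rho)$ and of $\pi_\rho$ the answer $x_i=b$ rules
out. Note that if $C$ does not conflict with $\rho$, then $C\setminus\rho$ is
the set of its literals on free variables.

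\begin{lemma}\label{lem:conflict}
Let $\rho$ be open.
\begin{itemize}
\item[(a)] Every $1$-certificate $c$ that does not conflict with $\rho$
satisfies $\sum_{(i,b)\in c\setminus\rho}q_\rho(i,b)\ge\delta$.
\item[(b)] Every $y\in Y(\rho)$ lies in some $C\in\cS$ with
$\sum_{(i,b)\in C\setminus\rho}a_\rho(i,b)\ge\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $c$ be as in (a), and let $y\in Y(\rho)$. Obtain $y'$ by overwriting $y$
with the literals of $c$. Then $f(y')=1$, and $y'$ differs from $y$ only on
free variables that $c$ fixes. With probability at least $\delta$, a subcube
$C\sim\mu_y$ contains $y$ but not $y'$. In this case $C$ conflicts with $c$ on
a free variable.

Since $\pi_\rho$ is a mixture of the $\mu_y$, a subcube $C\sim\pi_\rho$ also
conflicts with $c$ on a free variable with probability at least $\delta$. The
union bound gives (a). For (b), fix $y$ and average over $c\in A(\rho)$. Some
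$C$ in the support of $\mu_y$ conflicts on free variables with at least a
$\delta$-fraction of $A(\rho)$, and the union bound applies again.
\end{proof}

The next lemma shows that the frequencies along a branch are paid for by the
volume.

\begin{lemma}\label{lem:branch}
Let $\rho_0=\emptyset$ and $\rho_j=\rho_{j-1}\cup\{(i_j,b_j)\}$ for
$j=1,\ldots,d$, where $\rho_{j-1}$ is open and $x_{i_j}$ is free in it. Then
\[
\sum_{j=1}^d a_{\rho_{j-1}}(i_j,b_j)\le 1+\ln N
\qquad\text{and}\qquad
\sum_{j=1}^d q_{\rho_{j-1}}(i_j,b_j)\le 1+\ln s .
\]
\end{lemma}

\begin{proof}
Consider a move from $\rho$ to $\rho'=\rho\cup\{(i,b)\}$ where both subcubes
are open, and write $a=a_\rho(i,b)$, $q=q_\rho(i,b)$ and $\pi=\pi_\rho$. We
have $|A(\rho')|=(1-a)|A(\rho)|$, so $a\le\ln|A(\rho)|-\ln|A(\rho')|$.

We claim that $q\le h(\rho)-h(\rho')$. Let $\nu=\pi_{\rho'}$, which belongs to
$K(\rho')\subseteq K(\rho)$. The right derivative of
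$H((1-\varepsilon)\pi+\varepsilon\nu)$ at $\varepsilon=0$ is
$\sum_C\nu(C)\ln(1/\pi(C))-H(\pi)$, which is $+\infty$ if $\nu(C)>0=\pi(C)$ for
some $C$. Since $\pi$ maximizes $H$ on the convex set $K(\rho)$, the derivative
is at most $0$. So the support of $\nu$ lies in that of $\pi$, and
\begin{equation}\label{eq:opt}
\sum_C\nu(C)\ln\frac1{\pi(C)}\le H(\pi).
\end{equation}
Every subcube in the support of $\nu$ contains an input $y$ with $y_i=b$, and
so does not contain the literal $(i,1-b)$. The subcubes without this literal
have $\pi$-measure $1-q$, which is therefore positive. Apply Gibbs' inequality
to $\nu$ and to $\pi$ conditioned on these subcubes. With (\ref{eq:opt}) we get
\[
h(\rho')=H(\nu)\le\sum_C\nu(C)\ln\frac{1-q}{\pi(C)}\le H(\pi)+\ln(1-q)\le h(\rho)-q .
\]

Hence the first $d-1$ summands of the two sums add up to at most $\ln N$ and
$\ln s$, respectively. The last summands are at most $1$.
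\end{proof}

We define the {\em price} of the answer $x_i=b$ at $\rho$ as
\[
\lambda_\rho(i,b)=\alpha\cdot a_\rho(i,b)+\beta\cdot q_\rho(i,b),
\qquad\text{where}\quad
\alpha=\frac{\ln(4s)}{\delta},\quad \beta=\frac{\ln(2N)}{\delta}.
\]
The algorithm is as follows. Only the size of its output matters to us, not its
running time.

\medskip
\hrule
\begin{quote}
{\bf Algorithm} {\sc Split}

{\em Input:} A subcube $\rho$ (initially $\rho=\emptyset$).\\
{\em Output:} A decision tree that computes $f$ on $\rho$.
\begin{description}
\item[Step 1:] If $f$ is constant on $\rho$, return a leaf with that value.
\item[Step 2:] Choose a free variable $x_i$ with
$e^{-\lambda_\rho(i,0)}+e^{-\lambda_\rho(i,1)}\le1$.
\item[Step 3:] Return the tree that queries $x_i$ and, on answer $b$,
continues with {\sc Split}$(\rho\cup\{(i,b)\})$.
\end{description}
\end{quote}
\hrule
\medskip

\begin{lemma}\label{lem:exists}
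If $\rho$ is open, then a variable as required in Step~2 exists.
\end{lemma}

\begin{proof}
Suppose not. Let $X$ be a random input in $\rho$ whose free variables are
independent, with
\[
\Pr[X_i=b]=\frac{e^{-\lambda_\rho(i,b)}}{e^{-\lambda_\rho(i,0)}+e^{-\lambda_\rho(i,1)}}
\le e^{-\lambda_\rho(i,b)} .
\]
Every subcube $C$ that does not conflict with $\rho$ then satisfies
\begin{equation}\label{eq:prob}
\Pr[X\in C]\le\exp\Bigl(-\sum_{(i,b)\in C\setminus\rho}\lambda_\rho(i,b)\Bigr).
\end{equation}
By (\ref{eq:prob}) and Lemma~\ref{lem:conflict}(a), each term in $A(\rho)$
contains $X$ with probability at most $e^{-\beta\delta}=1/(2N)$. Hence
$\Pr[f(X)=1]\le1/2$.

Call $C\in\cS$ {\em rare} if $\Pr[X\in C]\le1/(4s)$. The probability that $X$
lies in a rare subcube is at most $1/4$. So some $y\in Y(\rho)$ lies in no rare
subcube. But by (\ref{eq:prob}) and Lemma~\ref{lem:conflict}(b), $y$ lies in
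some $C\in\cS$ with $\Pr[X\in C]\le e^{-\alpha\delta}=1/(4s)$. This is a
contradiction.
\end{proof}

\begin{theorem}\label{thm:split}
If $f$ has a DNF with $N$ terms and a $\delta$-separating set with $s$ members,
then
\[
\ln L(f)\le\frac2\delta\,\ln(4s)\,\ln(eN).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:exists}, {\sc Split} returns a decision tree for $f$. For a
leaf $u$, let $\Lambda(u)$ be the total price of the answers on its branch. By
Lemma~\ref{lem:branch},
\[
\Lambda(u)\le\alpha(1+\ln N)+\beta(1+\ln s)\le\frac2\delta\ln(4s)\ln(eN).
\]
The condition in Step~2 gives $\sum_u e^{-\Lambda(u)}\le1$, by induction on the
tree. So the number of leaves is at most $\max_u e^{\Lambda(u)}$.
\end{proof}

\begin{remark}
By Kraft's inequality, the leaves have a prefix code in which $u$ has length
$\lceil\Lambda(u)/\ln2\rceil$. This code plays the role of the compressed
sequences of moves in~\cite{egm}. A long run of moves that destroy almost no
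volume takes almost no bits.
\end{remark}

\section{Bounds on Size}\label{sec:size}

\subsection{Certificates from separating sets}

Theorem~\ref{thm:split} needs a DNF. We now show that a separating set already
provides one.

Fix an input $x$, and write $x^B$ for $x$ with the variables in $B$ flipped. A
{\em minimal block} is an inclusion-minimal set $B$ with $f(x^B)\ne f(x)$. A
subcube {\em hits} a set of variables if it fixes one of them. If a subcube
contains $x$ and hits every minimal block, then it is an $f(x)$-certificate.
Given the distributions $\mu_z$ of a $\delta$-separating set, define
\[
\theta(F)=\Pr_{C\sim\mu_x}[\,C\text{ hits }F\,]
\qquad\text{and}\qquad
F(C')=\{\,i\mid(i,1-x_i)\in C'\,\}
\]
for a set $F$ of variables and a subcube $C'$. The next lemma says that each
minimal block has a part which is easy to hit and is described by a single
subcube.

\begin{lemma}\label{lem:part}
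Let $B$ be a minimal block and $C'\sim\mu_{x^B}$. Then $F(C')\subseteq B$
always holds, and $\E[\theta(F(C'))]\ge\delta^2$.
\end{lemma}

\begin{proof}
The inclusion holds because $x^B\in C'$. Draw $C\sim\mu_x$ independently of
$C'$. With probability at least $\delta$ we have $x^B\notin C$, so that $C$
fixes some $i\in B$. Condition on such a $C$, and take the least such $i$. By
minimality, $f(x^{B\setminus\{i\}})\ne f(x^B)$. So with probability at least
$\delta$, the subcube $C'$ contains $x^B$ but not $x^{B\setminus\{i\}}$. Then
$(i,1-x_i)\in C'$, and $C$ hits $F(C')$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $f$ have a $\delta$-separating set $\cS$ with $s$ members, and put
$\ell=\lceil\delta^{-2}\ln(2s)\rceil$. Then $\dnf(f)\le s^\ell$, and
\[
\log L(f)=O(\delta^{-3}\log^3 s).
\]
\end{theorem}

\begin{proof}
Let $x$ be a $1$-input. Call $F(C')$ {\em heavy} if $C'\in\cS$ and
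$\theta(F(C'))\ge\delta^2$. There are at most $s$ heavy sets, and by
Lemma~\ref{lem:part} every minimal block contains one. Draw
$C_1,\ldots,C_\ell\sim\mu_x$ independently. A given heavy set is hit by none of
them with probability at most $e^{-\delta^2\ell}\le1/(2s)$. So for some choice
all heavy sets are hit, and the conjunction of $C_1,\ldots,C_\ell$ is a
$1$-certificate that contains $x$.

There are at most $s^\ell$ conjunctions of $\ell$ members of $\cS$, which proves
the first claim. Since $f$ is nonconstant, $s\ge2$, and the second claim
follows from Theorem~\ref{thm:split}.
\end{proof}

\subsection{Two-sided, one-sided and zero error}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Every nonconstant total Boolean function $f$ satisfies
\begin{itemize}
\item[(i)] $\log L(f)=O\bigl(\log L_2(f)\cdot\log(2\,\dnf(f))\bigr)$;
\item[(ii)] $\log L(f)=O(\log^3 L_2(f))$;
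\item[(iii)] $\log L(f)=O(\log^2 L_1(f))$.
\end{itemize}
\end{theorem}

\begin{proof}
Fixing the variables on which $f$ does not depend changes none of these
measures. By Proposition~\ref{prop:basic}(c) we may therefore assume
$n\le3L_2(f)$. By Proposition~\ref{prop:basic}(a), $f$ has a $1/6$-separating
set with at most $75L_2(f)^2$ members. Now (i) follows from
Theorem~\ref{thm:split}, and (ii) from Theorem~\ref{thm:general}. By
Proposition~\ref{prop:basic}(b), $\dnf(f)\le3L_1(f)^2$, so (iii) follows
from~(i).
\end{proof}

Part (i) is a size analogue of the bound of depth by $1$-certificate complexity
times block sensitivity~\cite{bbcmw}.

To remove the error from a randomized tree, we use Lemma~\ref{lem:part} with
one additional independent tree. This resembles the double sampling argument
for $\varepsilon$-nets~\cite{hw}.

\begin{theorem}\label{thm:zero}
Let $f$ have a bounded-error tree of size $S$, and put
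$\ell=\lceil18\ln(54S)\rceil$. Run $\ell$ independent copies of it. Output the
value of $f$ if the answers seen form a certificate, and ``?'' otherwise. This
is a zero-error tree for $f$. Consequently,
\[
\log L_0(f)=O(\log^2L_2(f))\qquad\text{and}\qquad R_0(f)=O(R(f)^2).
\]
\end{theorem}

\begin{proof}
For each input $z$, let $\mu_z$ be the distribution of $T[z]$. By
(\ref{eq:third}), Lemma~\ref{lem:part} applies with $\delta=1/3$. Fix $x$, let
$T_1,\ldots,T_\ell$ be the trees that are run, and let $U$ be a further
independent tree. Consider two events:
\begin{itemize}
\item[$E$:] some minimal block is hit by none of $T_1[x],\ldots,T_\ell[x]$;
\item[$E'$:] $U$ has a leaf $C'$ such that $\theta(F(C'))\ge1/18$, and $F(C')$
is hit by none of $T_1[x],\ldots,T_\ell[x]$.
\end{itemize}
For fixed $U$ there are at most $S$ leaves, so $\Pr[E']\le Se^{-\ell/18}\le1/54$.

Now fix $T_1,\ldots,T_\ell$ such that $E$ holds, with block $B$, and let
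$C'=U[x^B]$. By Lemma~\ref{lem:part}, $F(C')\subseteq B$, and $\theta(F(C'))$
has mean at least $1/9$. As $\theta\le1$, we have $\theta(F(C'))\ge1/18$ with
probability at least $1/18$. Thus $\Pr[E']\ge\Pr[E]/18$, which gives
$\Pr[E]\le1/3$. If $E$ fails, the answers seen form a certificate.

The new tree has size at most $S^\ell$, which proves the first bound. A tree of
depth $R(f)$ has size at most $2^{R(f)}$. For it we get $\ell=O(R(f))$, which
proves the second bound.
\end{proof}

\subsection{AND, OR and quantum queries}

An AND query or OR query returns the conjunction or disjunction of an arbitrary
set of variables. The translations between such queries and size in the next
proof are standard; cf.~\cite{cdmrs}.

\begin{corollary}\label{cor:andor}
If $f$ can be computed with bounded error by $k$ randomized AND and OR queries,
then it can be computed deterministically by $O(k^3\log^3n)$ such queries.
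\end{corollary}

\begin{proof}
Each query can be answered by a tree of rank at most $1$, which reads variables
until the answer is known. By (\ref{eq:rank}), $L_2(f)\le(n+1)^k$, so
$\log L(f)=O(k^3\log^3n)$ by Theorem~\ref{thm:main}.

A tree with at least two leaves has a node with between a third and two thirds
of the leaves below it. One AND query and one OR query decide whether the input
reaches this node. If it does, continue with the subtree of the node. Otherwise
delete that subtree and bypass its parent. After $O(\log L(f))$ rounds a single
leaf remains.
\end{proof}

Separating sets also arise from quantum algorithms. The approximate sparsity of
polynomials in subcube indicators cannot give the next result, since an exact
sum of few such indicators may require very large trees~\cite{cdl}.

\begin{corollary}\label{cor:quantum}
Let $\cQ$ be a set of $M$ subcubes. Suppose that a quantum algorithm computes
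$f(x)$ with error at most $1/3$, using $Q$ queries to the string of bits
$([x\in C])_{C\in\cQ}$. Then $\log L(f)=O(Q^6\log^3(M+n))$.
\end{corollary}

\begin{proof}
Let $\nu_x$ be the distribution on $\cQ$ obtained by running the algorithm on
$x$ and measuring the query register just before a uniformly random query. Let
$f(y)\ne f(x)$, and let $\Delta$ be the set of members of $\cQ$ that contain
exactly one of $x$ and $y$. By the hybrid argument~\cite{bbbv} and the
Cauchy--Schwarz inequality, the final states on $x$ and $y$ have Euclidean
distance at most $2Q\sqrt{\nu_x(\Delta)}$. This distance bounds the difference
of the acceptance probabilities, so $\nu_x(\Delta)\ge1/(36Q^2)$.

Define $\mu_x$ by drawing $C\sim\nu_x$. If $x\in C$, return $C$. Otherwise
return one literal that is true at $x$ and conflicts with $C$. The result
always contains $x$, and it does not contain $y$ if $C\in\Delta$. So $\cQ$
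together with the $2n$ single literals is $1/(36Q^2)$-separating, and
Theorem~\ref{thm:general} applies.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

We show that the two quadratic bounds on size are optimal. The construction is
in the spirit of the pointer functions of~\cite{gpw,abblss}, but the pointers
are written in unary.

Let $m\ge2$, and let $J$ be the set of all subsets of $\{1,\ldots,6m\}$ with
$4m$ elements. The variables are $x_{i,I}$ for $1\le i\le6m$ and $I\in J$, and
the vector $(x_{i,I})_{I\in J}$ is {\em cell} $i$. A cell {\em points to} $I$ if
it has a $1$ in position $I$ and $0$ everywhere else. Let $c_I$ be the subcube
which states that all cells $i\in I$ point to $I$. Define $f_m(x)=1$ if and only
if $x\in c_I$ for some $I\in J$. The number of variables is
$n=6m|J|\le2^{8m}$.

\begin{theorem}\label{thm:lower}
The function $f_m$ has a one-sided-error tree of rank at most $2$ and size at
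most $n^2\le2^{16m}$. However, $L(f_m)\ge L_0(f_m)\ge2^{m^2}/3$.
\end{theorem}

\begin{proof}
Choose a cell uniformly at random, and read it in a fixed order up to the first
$1$. If there is none, output $0$. If it is in position $I$, check the literals
of $c_I$ one by one. Output $0$ at the first false literal, and $1$ if all are
true. This is correct on every $0$-input. If $x\in c_I$, the chosen cell belongs
to $I$ with probability $2/3$, and then the output is $1$. Mark the answer $1$
in the first phase, and a false literal in the second phase, as left moves. This
shows that the rank is at most $2$. The size is at most $1+|J|(n+1)\le n^2$.

For the lower bound, let the variables of $X$ be independent, each equal to $1$
with probability $2^{-m}$. Then
$\Pr[f_m(X)=1]\le|J|\,2^{-4m^2}\le2^{6m-4m^2}\le1/2$.

We claim that $\Pr[X\in C]\le2^{-m^2}$ for every $0$-certificate $C$. Let $P$ be
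the set of cells in which $C$ fixes some variable to $1$. If $|P|\ge m$, the
claim is clear. Otherwise at least $\binom{5m}{4m}\ge5^m$ sets $I\in J$ are
disjoint from $P$. For each of them $C$ must conflict with $c_I$, and it can do
so only by fixing $x_{i,I}=0$ for some $i\in I$. These variables are distinct
for distinct $I$. Therefore
\[
\Pr[X\in C]\le(1-2^{-m})^{5^m}\le e^{-(5/2)^m}\le2^{-m^2},
\]
which proves the claim.

A zero-error tree outputs $0$ on $X$ with probability at least
$\frac23\cdot\frac12=\frac13$, and so does some tree in its support. The leaves
of that tree with label $0$ are $0$-certificates. By the claim there are at
least $2^{m^2}/3$ of them.
\end{proof}

Thus Theorem~\ref{thm:main}(iii) and the size bound of Theorem~\ref{thm:zero}
are tight up to constant factors, and the exponent in
Theorem~\ref{thm:main}(ii) cannot be below $2$. Lowering that exponent at all
is at least as hard as improving Nisan's theorem. This follows from the known
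device of replacing variables by parities~\cite{urq}.

\begin{proposition}\label{prop:transfer}
If $\log L(f)=O(\log^\gamma L_2(f))$ for all nonconstant total $f$, then
$D(f)=O(R(f)^\gamma)$ for all total $f$.
\end{proposition}

\begin{proof}
Obtain $g$ from $f$ by replacing each variable by the parity of a pair of new
variables. Then $L_2(g)\le4^{R(f)}$. In a deterministic tree for $g$, follow
both answers whenever the first variable of a pair is queried. When the second
one is queried, follow the answer that gives the parity chosen by an optimal
adversary for $f$. Every branch followed completes at least $D(f)$ pairs, and
so passes at least $D(f)$ nodes at which both answers are followed. Hence
$L(g)\ge2^{D(f)}$.
\end{proof}

\section{Rank and Randomized Rank}\label{sec:rank}

We turn to the conjecture of~\cite{cmp} that $\rk(f)$ is bounded by a polynomial
in $\rk_2(f)$ for all total $f$. The functions of Section~\ref{sec:lower} show
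that $\rk(f)$ is not bounded by any function of $\rk_2(f)$.

\begin{theorem}\label{thm:counter}
We have $\rk_2(f_m)\le\rk_1(f_m)\le2$ and $\rk(f_m)=\Omega(\log n)$.
\end{theorem}

\begin{proof}
The upper bound is part of Theorem~\ref{thm:lower}. By that theorem and
(\ref{eq:rank}), $\rk(f_m)\ge(m^2-2)/\log(n+1)$. Since $\log n\le8m$, this is
$\Omega(m)$, and hence $\Omega(\log n)$.
\end{proof}

For the converse we use the frequencies of Section~\ref{sec:split} again. This
time we count left moves directly, as in the analysis of algorithm~A
in~\cite{egm}.

\begin{theorem}\label{thm:rank}
Every nonconstant total $f$ satisfies
$\rk(f)=O(\rk_2(f)\cdot\rk_1(f)\cdot\log n)$. Consequently,
\[
\rk(f)=O(\rk_1(f)^2\log n)\qquad\text{and}\qquad\rk(f)=O(\rk_2(f)^3\log^2n).
\]
\end{theorem}

\begin{proof}
Let $k=\rk_2(f)$ and $k'=\rk_1(f)$, so that $1\le k\le k'$. By (\ref{eq:rank})
and Proposition~\ref{prop:basic}, $f$ has a $1/6$-separating set with
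$s\le25n(n+1)^k$ members and a DNF with $N\le n(n+1)^{k'}$ terms. Define the
frequencies with respect to these. We claim that for every open $\rho$, some
literal $(i,b)$ on a free variable satisfies
\begin{equation}\label{eq:freq}
a_\rho(i,b)\ge\frac1{12k}\qquad\text{or}\qquad q_\rho(i,b)\ge\frac1{36k'} .
\end{equation}

Let $X$ be uniform in $\rho$. On input $X$, each query to a free variable leads
to a left move with probability $1/2$. So a tree of rank at most $r$ queries at
most $2r$ free variables in expectation.

Suppose first that $\Pr[f(X)=0]\ge1/2$, and draw $T$ from the bounded-error tree
of rank $k$. Let $y\in Y(\rho)$ and $c\in A(\rho)$. By (\ref{eq:third}) and the
first paragraph of the proof of Lemma~\ref{lem:conflict}, the leaf $T[y]$
conflicts with $c$ on a free variable with probability at least $1/3$. Averaging
over $c$ and $y$ gives
\[
\E\sum_{(i,b)\in T[X]\setminus\rho}a_\rho(i,b)\ge\frac16 .
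\]
The sum has at most $2k$ summands in expectation, so the first alternative of
(\ref{eq:freq}) holds for some literal.

Otherwise, the one-sided-error tree of rank $k'$ outputs $1$ on $X$ with
probability at least $1/3$. So with positive probability it reaches a leaf $c$
with label $1$ after at most $6k'$ queries to free variables. This leaf is a
$1$-certificate that does not conflict with $\rho$.
Lemma~\ref{lem:conflict}(a) with $\delta=1/6$ gives the second alternative. This
proves the claim.

Now build a tree by querying, at each open $\rho$, the variable of a literal
$(i,b)$ that satisfies (\ref{eq:freq}). Mark the answer $b$ as left. By
Lemma~\ref{lem:branch}, each branch has at most
\[
12k(1+\ln N)+36k'(1+\ln s)=O(kk'\log n)
\]
left moves. This proves the first bound, and the second follows from $k\le k'$.

For the third, apply Theorem~\ref{thm:zero} with $S=(n+1)^k$ and replace ``?''
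by $0$. The result is a one-sided-error tree of rank $O(k^2\log n)$, so
$k'=O(k^2\log n)$.
\end{proof}

\section{Conclusion}

We have shown that Nisan's cubic and quadratic bounds hold for the logarithm of
decision tree size, and that bounded error can be turned into zero error at a
quadratic cost. Both quadratic bounds are optimal. For rank, no bound
independent of $n$ exists, and we have determined the dependence on $n$ for
one-sided error and constant randomized rank.

For two-sided error, the best exponent for size remains between $2$ and $3$. By
Proposition~\ref{prop:transfer}, an exponent below $3$ would also be a new
result on depth. We also do not know whether constant randomized rank with
two-sided error allows rank $\omega(\log n)$, or whether the dependence on $M$
in Corollary~\ref{cor:quantum} can be removed.

\end{document}
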